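# A smoothing theorem for positive closed currents of bidimension (1,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly's regularization theorem bounds the positivity lost in smoothing a closed positive $(1,1)$-current. In higher bidegree there are no plurisubharmonic potentials, and much less is known. This article treats currents of bidimension $(1,1)$ on an arbitrary compact Kähler manifold. Such a current is shown to be a limit of smooth closed positive forms, with no loss, as soon as it charges no proper analytic subset. A necessary and sufficient numerical criterion is given for currents that may charge arbitrary divisors and certain submanifolds of higher codimension (*e.g.* curves with semistable normal bundle). Applications to manifolds with nef tangent bundle and to sequences of curves follow.

## 1 Introduction

Convolution smooths a closed positive current on $\mathbb C^n$ and keeps it closed and positive. On a compact manifold this may be impossible, as the exceptional curve of a blown-up surface shows. The purpose of this article is to identify the obstructions for currents of bidimension $(1,1)$.

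### 1.1 Problem, hypothesis and results

**Basic notions.** Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n\ge2$. Write $\mathcal C(X)$ for the cone of closed positive currents of bidimension $(1,1)$. A current $T\in\mathcal C(X)$ *charges* a set if the measure $\sigma_T=T\wedge\omega$ gives it positive mass. The intersection number of the class of $T$ with a divisor or a $(1,1)$-class is written $T\cdot D$.

A *balanced form* is a smooth, closed, strictly positive $(n-1,n-1)$-form, *i.e.* the $(n-1)$-th power of a balanced metric [Mi]. On a curve the term will mean a positive constant. A current is *smoothable* if it is a weak limit of balanced forms. Smoothable currents form a closed convex cone, which contains all smooth closed positive forms.

Let $Z$ be a submanifold of codimension at least 2 that is not charged by $T$. Let $\widetilde T$ be the strict transform of $T$ on the blow-up along $Z$ (see §3.2), and let $E$ be the exceptional divisor. Set
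$$e(T,Z)=\widetilde T\cdot E .$$
This number vanishes when $T$ is smooth. When $T$ is a curve, it counts the points where the curve meets $Z$.

**Problem.** Which currents of $\mathcal C(X)$ are smoothable?

**Assumption.** Let $N$ be a holomorphic bundle of rank $r$, let $\pi:\mathbb P(N)\to Z$ be its bundle of lines, and put $h=c_1(\mathcal O(1))$. Call $N$ *numerically projectively flat* if $h+\pi^*c_1(N)/r$ is nef. On a curve this is the same as semistability [Laz, §6.4].

Say that $T$ is *well stratified* if $T=T_0+T_1+\dots+T_k$ in $\mathcal C(X)$, with $k\geq0$, where

* $T_0$ charges no analytic set of codimension $\ge2$;
* for $i\geq 1$, $T_i$ is supported on a connected submanifold $Z_i$ of positive dimension and of codimension $r_i\ge2$, and charges no proper analytic subset of $Z_i$;
* the $Z_i$ are disjoint, and their normal bundles $N_i$ are numerically projectively flat.

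Nothing is asked of the divisors charged by $T_0$. They may be singular and infinite in number.

**Theorem 1.1.1:** *A current of $\mathcal C(X)$ that charges no proper analytic subset is smoothable. More generally, a well stratified current $T$ is smoothable if and only if*

1. *$T\cdot D\ge0$ for every prime divisor $D$, and*
2. *$e(T_0,Z_i)+\frac1{r_i}\,T_i\cdot c_1(N_i)\ge0$ for $i=1,\dots,k$.*

The second result puts no assumption on the current.

**Theorem 1.1.2:** *Every $T\in\mathcal C(X)$ is a weak limit of finite sums $\sum_j(f_j)_*\Omega_j$, where $f_j:Z_j\to X$ is a Kähler desingularization of an irreducible analytic subset and $\Omega_j$ is a balanced form on $Z_j$. If the tangent bundle of $X$ is nef, then every $T\in\mathcal C(X)$ is smoothable.*

**Related works.** Demailly [De1, De2] smooths currents of bidegree $(1,1)$ with a loss of positivity bounded by the curvature of $X$ times the Lelong numbers. This settles the problem on surfaces, where Chiose and Toma [CT] also treat $dd^c$-closed currents. On homogeneous manifolds one can average over the automorphism group, in any bidegree. On a general Kähler manifold, Dinh and Sibony [DS] write any closed positive current as a *difference* of two limits of smooth closed positive forms.

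The corresponding problem for cohomology classes is solved. The closure of the cone of classes of balanced forms is the movable cone of [BDPP]. This follows from work of Toma [To] and Fu–Xiao [FX], together with the duality theorem proved by Witt Nyström [WN] for projective manifolds and by Tosatti in general (see [DNN, §3]).

The closest earlier result is due to Dinh, Nguyen and Nguyên [DNN, Theorem 1.5]: a positive $dd^c$-closed current of bidimension $(1,1)$ that charges no proper analytic subset has a movable class. For closed currents, Theorem 1.1.1 approximates the current itself and not only its class. The example below shows that these are different questions. The analyticity theorem of [DNN] is an essential ingredient of the proof.

### 1.2 Examples and applications

**Example.** Let $X\subset\mathbb P^4$ be a smooth quintic and $L\subset X$ a line with normal bundle $\mathcal O(-1)^{\oplus2}$. Every prime divisor is ample, so condition 1 always holds. If $T_0$ charges no curve, the theorem says that $T_0+\lambda[L]$, with $\lambda\geq0$, is smoothable exactly when $\lambda\le e(T_0,L)$. In particular $\omega^2+\lambda[L]$ is not smoothable for any $\lambda>0$, although its class contains a balanced form.

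Now let $T_0$ be the Fubini–Study average of the quartics residual to $L$ in the planes through $L$. Then $e(T_0,L)=4$, and $T_0+\lambda[L]$ is smoothable if and only if $\lambda\le4$.

**Applications.** Call a sequence $T_j\in\mathcal C(X)$ *generic* if $\sigma_{T_j}(A)\to0$ for every proper analytic subset $A$. An example is $T_j=[C_j]/\int_{C_j}\omega$, where the $C_j$ are irreducible curves and each proper analytic subset contains only finitely many of them.

**Corollary 1.2.1:** *The smoothable currents are exactly the limits of generic sequences.*

This is proved in §3.1. There is also a Nakai–Moishezon criterion for forms that need not be closed.

**Corollary 1.2.2:** *Let $\alpha$ be a smooth real $(1,1)$-form. There is a smooth real $1$-form $\beta$ with $\alpha+(d\beta)^{1,1}>0$ if and only if, for some $\epsilon>0$,*
$$\int_Z f^*(\alpha-\epsilon\omega)\wedge\Omega\ge0$$
*for every Kähler desingularization $f:Z\to X$ of an irreducible analytic subset of positive dimension and every balanced form $\Omega$ on $Z$.*

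*Proof.* Necessity is Stokes' theorem. Suppose that no $\beta$ exists. Separating the affine space $\{\alpha+(d\beta)^{1,1}\}$ from the open cone of strictly positive forms gives a nonzero $T\in\mathcal C(X)$ with $\langle T,\alpha\rangle\le0$. By Theorem 1.1.2, the displayed inequalities would give $\langle T,\alpha\rangle\ge\epsilon\langle T,\omega\rangle>0$. ∎

**On the assumption.** No necessary and sufficient numerical criterion is claimed for currents that are not well stratified. For curves with unstable normal bundle, the method gives the following bounds. Here $\mu_{\min}$ and $\mu_{\max}$ are the extreme Harder–Narasimhan slopes.

**Proposition 1.2.3:** *Let $n\ge3$ and $T=T_0+\sum_{i=1}^k\lambda_i[C_i]$ with $\lambda_i>0$. Suppose that the $C_i$ are disjoint smooth connected curves, that $T_0$ charges no analytic set of codimension $\geq2$, and that $T\cdot D\ge0$ for every prime divisor $D$. For $T$ to be smoothable, it is*

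* *sufficient that $e(T_0,C_i)+\lambda_i\mu_{\min}(N_i)\ge0$ for all $i$;*
* *necessary that $e(T_0,C_i)+\lambda_i\mu_{\max}(N_i)\ge0$ for all $i$.*

### 1.3 Outline of the proof

**Duality.** The starting point is the Hahn–Banach method of Sullivan [Su], Harvey–Lawson [HL], Michelsohn [Mi] and Lamari [Lam]. It reduces smoothability to the inequality $\langle T,\alpha\rangle\ge0$ for every form $\alpha$ that acts on smooth closed forms as some positive $(1,1)$-current $P$ does. Formally $\langle T,\alpha\rangle=\int T\wedge P$. However, $P$ is not closed, so it has no potential with which to define this product.

**The heat equation.** The Hodge heat flow replaces the potential. It smooths $P$ without disturbing the duality, and the positivity lost at a point is asymptotically bounded by the Lelong number of $P$ there. Hence only the mass of $T$ on $\{\nu(P,\cdot)>0\}$ matters. By [DNN], this set is a countable union of analytic sets.

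**Strata.** The divisorial part of $P$ is split off and handled by condition 1. A stratum $Z_i$ of higher codimension is blown up, and $T_i$ is spread over the exceptional divisor. Condition 2 is exactly what allows this to be done without creating a negative intersection with that divisor.

## 2 Parabolic analysis à la Demailly

This section proves an analogue, for currents that are not closed, of the estimate of [De2]. The interplay between heat flow and positivity of $(1,1)$-forms is classical (see Ni and Tam [NT]). Heat regularization of potentials with a small loss is used in [GE, §3].

### 2.1 Definition and properties of the test currents

**Definition 2.1.1:** A positive $(1,1)$-current $P$ *represents* a smooth real $(1,1)$-form $\alpha$ if $\langle P,\Theta\rangle=\int_X\alpha\wedge\Theta$ for every smooth closed real $(n-1,n-1)$-form $\Theta$.

**Lemma 2.1.2:** *A current $T\in\mathcal C(X)$ is smoothable if and only if $\langle T,\alpha\rangle\ge0$ for every $\alpha$ represented by a positive current.*

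*Proof.* The inequality holds for balanced forms, hence for their limits.

Suppose that $T$ is not smoothable. The Hahn–Banach theorem gives a smooth $\alpha$ with $\langle T,\alpha\rangle<0$ and $\int\alpha\wedge\Theta\ge0$ for all smooth closed positive $\Theta$. Consider the functional $\Theta\mapsto\int\alpha\wedge\Theta$ on closed real $(n-1,n-1)$-forms. Every smooth real $(n-1,n-1)$-form is dominated by a multiple of the closed form $\omega^{n-1}$. By M. Riesz's extension theorem, the functional therefore extends to a positive linear functional on all smooth real $(n-1,n-1)$-forms. This extension is a positive current representing $\alpha$. ∎

Let $Q$ be a positive $dd^c$-closed $(1,1)$-current. In a holomorphic chart, the function
$$r\longmapsto r^{2-2n}\int_{|z-x|<r}Q\wedge(dd^c|z|^2)^{n-1}$$
is nondecreasing [Sk]. Its normalized limit at $0$ is the Lelong number $\nu(Q,x)$, which does not depend on the chart [AB].

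**Theorem 2.1.3** ([DNN, Theorem 1.2], in bidegree $(1,1)$)**:** *Let $Q$ be a positive $dd^c$-closed $(1,1)$-current on a compact Kähler manifold. For every $\epsilon>0$, the set $\{\nu(Q,\cdot)\ge\epsilon\}$ is a proper analytic subset. Moreover $Q=\sum_j\lambda_j[D_j]+Q_0$, where the $D_j$ are at most countably many prime divisors, $\lambda_j>0$, and $Q_0$ is positive and $dd^c$-closed. Each set $\{\nu(Q_0,\cdot)\ge\epsilon\}$ is analytic of codimension at least 2.*

Suppose that $P$ represents $\alpha$, and choose $A$ so that $\theta=A\omega-\alpha$ is positive. Then $Q=P+\theta$ acts on closed forms as $A\omega$ does, so it is positive and $dd^c$-closed. Since $\theta$ is smooth, $P$ has Lelong numbers $\nu(P,x)=\nu(Q,x)$. Put $\sigma_P=P\wedge\omega^{n-1}/(n-1)!$. Below, $B(x,r)$ is a geodesic ball, and the constants $c_i$ depend only on $(X,\omega)$.

**Lemma 2.1.4:** *Let $P$ represent $\alpha$.*

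a. *The ratio $m(x,r)=r^{2-2n}\sigma_P(B(x,r))$ is bounded on $X\times\,]0,\infty[$, and $\limsup_{r\to0}m(x,r)\le c_1\nu(P,x)$.*

b. *The function $\nu(P,\cdot)$ is bounded, and $\{\nu(P,\cdot)\ge\epsilon\}$ is a proper analytic subset for every $\epsilon>0$.*

c. *One can write $P=\sum_j\lambda_j[D_j]+P_0$ with $\lambda_j>0$ and $P_0$ positive, so that $\nu(P_0,\cdot)$ vanishes outside a countable union of analytic sets of codimension $\geq2$. The current $P_0$ represents $\alpha-\eta$, where $\eta$ is a smooth closed $(1,1)$-form cohomologous to $\sum_j\lambda_j[D_j]$.*

*Proof.* Part (a) and the boundedness in (b) follow from the monotonicity above, applied to $Q$ in a finite atlas. The rest of (b) is Theorem 2.1.3.

For (c), take $P_0=Q_0-\theta$. Its coefficients are measures. It coincides with $P$ outside $\bigcup D_j$, and with $Q_0$ on the Lebesgue-null set $\bigcup D_j$. Hence it is positive. The remaining claims follow from Theorem 2.1.3 and Definition 2.1.1. ∎

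### 2.2 Estimate on the solutions of $\partial_t\gamma+\Delta\gamma=0$

Let $\Delta=dd^*+d^*d$ and $H_t=e^{-t\Delta}$. For $t>0$, the operator $H_t$ maps currents continuously to smooth forms, and it commutes with $d$. Since $\omega$ is Kähler, it preserves bidegrees. It is real, self-adjoint and commutes with the Hodge star, so it is symmetric for the pairing $\int\gamma\wedge\gamma'$.

Write $h_t$ for the heat operator on functions and $k_t(x,y)$ for its kernel.

**Lemma 2.2.1:** *For every positive $(1,1)$-current $P$ and every $t>0$,*
$$H_tP\ \ge\ -(e^{c_2t}-1)\,u_t\,\omega,\qquad\text{where } u_t(x)=\int_Xk_t(x,y)\,d\sigma_P(y).$$

*Proof.* By a partition of unity and convolution, $P$ is a weak limit of smooth semipositive forms, which need not be closed. Both sides pass to the limit pointwise. It is thus enough to treat a smooth form $\gamma\ge0$.

Give a real $(1,1)$-form the Euclidean norm of its eigenvalues with respect to $\omega$. On such forms the Weitzenböck formula reads $\Delta=\nabla^*\nabla+\mathcal R$, where $\mathcal R$ is a bundle endomorphism. Let $c_2$ bound its norm, and put $G_t=e^{-t\nabla^*\nabla}$. Two standard facts will be used.

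* The cone of semipositive forms is closed, convex and invariant under parallel transport. Hence $G_t\gamma\ge0$, by Hamilton's maximum principle [Ha].
* Kato's inequality gives $|G_t\gamma'|\le h_t|\gamma'|$ and $|H_t\gamma'|\le e^{c_2t}h_t|\gamma'|$ for every real $(1,1)$-form $\gamma'$ [HSU].

Duhamel's formula reads $H_t\gamma-G_t\gamma=-\int_0^tG_{t-s}\mathcal RH_s\gamma\,ds$. It yields
$$|H_t\gamma-G_t\gamma|\le\int_0^tc_2e^{c_2s}\,h_{t-s}h_s|\gamma|\,ds=(e^{c_2t}-1)\,h_t|\gamma| .$$
Since $\gamma\geq0$, one has $|\gamma|\le\operatorname{tr}_\omega\gamma$, and $\operatorname{tr}_\omega\gamma$ is the density of $\sigma_\gamma$. So $h_t|\gamma|\le u_t$, and the claim follows from $G_t\gamma\geq0$. ∎

### 2.3 An *a priori* bound on the pairing

**Proposition 2.3.1:** *If $P$ represents $\alpha$ and $T\in\mathcal C(X)$, then*
$$\langle T,\alpha\rangle\ \ge\ -c_3\int_X\nu(P,x)\,d\sigma_T(x).$$

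*Proof.* The form $H_tT$ is smooth, real, closed and of bidegree $(n-1,n-1)$. Hence
$$\langle T,H_tP\rangle=\langle P,H_tT\rangle=\int_X\alpha\wedge H_tT\ \longrightarrow\ \langle T,\alpha\rangle\qquad(t\to0).$$
Lemma 2.2.1 then gives
$$\langle T,\alpha\rangle\ge-c_2\limsup_{t\to0}\int_X t\,u_t\,d\sigma_T .$$

For $t\le1$ one has the Gaussian bound $k_t(x,y)\le c_4t^{-n}e^{-d(x,y)^2/5t}$ [LY]. Cut $X$ into the shells $(j-1)\sqrt t\le d(x,y)<j\sqrt t$. This gives
$$t\,u_t(x)\le c_4\sum_{j\ge1}j^{2n-2}e^{-(j-1)^2/5}\,m(x,j\sqrt t).$$
By Lemma 2.1.4.a, the functions $tu_t$ are uniformly bounded, and $\limsup_{t\to0}tu_t(x)\le c_5\nu(P,x)$ at every point. Fatou's lemma for upper limits of bounded functions concludes the proof. ∎

## 3 Realizing Sullivan's method

Currents with no mass in codimension two are treated first (§3.1). The other cases are reduced to this one on a blow-up (§§3.2–3.4). Theorem 1.1.2 is proved in §3.5.

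### 3.1 Currents without mass in codimension two

**Proposition 3.1.1:** *A current $T\in\mathcal C(X)$ is smoothable in each of the following cases:*

a. *$T$ charges no proper analytic subset;*

b. *$T$ charges no analytic set of codimension $\ge2$, and $T\cdot D\ge0$ for every prime divisor $D$.*

*Proof.* Let $P$ represent $\alpha$. In case (a), $\nu(P,\cdot)$ vanishes $\sigma_T$-almost everywhere by Lemma 2.1.4.b. So $\langle T,\alpha\rangle\geq0$ by Proposition 2.3.1.

In case (b), use the decomposition of Lemma 2.1.4.c. The function $\nu(P_0,\cdot)$ vanishes $\sigma_T$-almost everywhere, so $\langle T,\alpha-\eta\rangle\ge0$. The series $\sum\lambda_j[D_j]$ converges in mass, hence in cohomology. Therefore $\langle T,\eta\rangle=\sum_j\lambda_j\,T\cdot D_j\ge0$, and again $\langle T,\alpha\rangle\geq0$.

In both cases Lemma 2.1.2 applies. ∎

*Proof of Corollary 1.2.1.* Any sequence of balanced forms is generic. Conversely, let $T_j\to T$ be generic and let $P$ represent $\alpha$. Put $A_\epsilon=\{\nu(P,\cdot)\ge\epsilon\}$. Proposition 2.3.1 gives
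$$\langle T_j,\alpha\rangle\ge-c_3\Big(\epsilon\,\sigma_{T_j}(X)+\sigma_{T_j}(A_\epsilon)\,\sup_X\nu(P,\cdot)\Big).$$
Let $j\to\infty$, then $\epsilon\to0$, and apply Lemma 2.1.2. ∎

### 3.2 Passing to a blow-up

Two classical facts will be used.

* *The Skoda–El Mir theorem* [De3, III.2]. A closed positive current of finite mass outside an analytic set $A$ extends by zero to a closed current. Consequently $\mathbf 1_AT\in\mathcal C(X)$ whenever $T\in\mathcal C(X)$.
* *The support theorem* [Fe, 4.1.15]. A closed positive current supported on a submanifold is the direct image of a closed positive current on that submanifold. The two will be identified.

**Lemma 3.2.1:** *Let $p:Y\to X$ be a composition of blow-ups with smooth centers, and let $B\subset X$ be the image of its exceptional set.*

a. *If $T\in\mathcal C(X)$ does not charge $B$, its lift to $Y\smallsetminus p^{-1}(B)$ extends by zero to a current $\widetilde T\in\mathcal C(Y)$, and $p_*\widetilde T=T$.*

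b. *If $T'\in\mathcal C(Y)$ is smoothable, so is $p_*T'$.*

c. *If $T\in\mathcal C(X)$ is smoothable, there is $T'\in\mathcal C(Y)$ with $p_*T'=T$ and $T'\cdot E=0$ for every exceptional prime divisor $E$.*

*Proof.* (a) The usual construction gives a Kähler form $\omega_Y$ on $Y$ that equals $A\omega+dd^c\varphi$ over $X\smallsetminus B$. Here $\varphi$ is smooth outside $B$ and tends to $-\infty$ along $B$. Let $\varphi_M$ be a regularized maximum of $\varphi$ and $-M$. The form $A\omega+dd^c\varphi_M$ is smooth and semipositive on $X$, and it equals $\omega_Y$ on $\{\varphi>1-M\}$. Hence
$$\int_{\{\varphi>1-M\}}T\wedge\omega_Y\le A\int_XT\wedge\omega .$$
So the lift has finite mass, and the Skoda–El Mir theorem applies.

(b) If $\Theta$ is a balanced form on $Y$, then $p_*\Theta$ charges no proper analytic subset. It is smoothable by Proposition 3.1.1.a. Now pass to the limit.

(c) Let $\Theta_j\to T$ be balanced forms. The mass of $p^*\Theta_j$ depends continuously on the class of $\Theta_j$, so it is bounded. Let $T'$ be a cluster value. Then $p_*T'=T$. Moreover $\int_Ep^*\Theta_j=0$, because $\dim p(E)\le n-2$. ∎

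### 3.3 Spreading a current over the exceptional divisor

Let $Z\subset X$ be a connected submanifold of dimension $m\ge1$ and codimension $r\ge2$, with normal bundle $N$. The exceptional divisor of the blow-up along $Z$ is $\pi:E=\mathbb P(N)\to Z$, and $E|_E=-h$.

**Definition 3.3.1:** A current $R\in\mathcal C(Z)$ *spreads up to degree $b$* if, for every $a<b$, there is $S\in\mathcal C(E)$ such that $\pi_*S=R$, $S\cdot E=a$, and $S$ charges no proper analytic subset of $E$.

**Lemma 3.3.2:** *Suppose that $N$ is numerically projectively flat and that $R$ charges no proper analytic subset of $Z$. Then $R$ spreads up to degree $R\cdot c_1(N)/r$.*

*Proof.* The class $\xi=h+\pi^*c_1(N)/r$ is nef and relatively ample. So for $\delta>0$ the class $\xi+\delta\pi^*\{\omega\}$ contains a Kähler form $\kappa$. Put $S=\pi^*R\wedge\kappa^{r-1}$. The fibers have $\kappa$-volume one, hence $\pi_*S=R$.

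A proper analytic subset of $E$ contains whole fibers only over a proper analytic subset of $Z$. By Fubini's theorem, it is not charged by $S$.

From $\pi_*h^{r-1}=1$ and $\pi_*h^r=-c_1(N)$ one gets $\pi_*\xi^r=0$. Thus $S\cdot\xi=(r-1)\delta\langle R,\omega\rangle$, and
$$S\cdot E=\tfrac1r\,R\cdot c_1(N)-(r-1)\delta\langle R,\omega\rangle .$$
Take $\delta$ so small that this exceeds $a$. The smooth closed positive form $V=\pi^*\omega^m\wedge\kappa^{r-2}$ satisfies $\pi_*V=0$ and $V\cdot E<0$. Adding a positive multiple of $V$ to $S$ brings the degree to $a$. ∎

For a balanced form $\Omega$ on $Z$, let $\mu_{\min}(N,\Omega)$ be the infimum of $\Omega\cdot c_1(G)/\operatorname{rk}G$ over the nonzero torsion-free quotients $G$ of $N$. Write $\Omega=g^{m-1}$, taking any metric $g$ when $m=1$. Put $dV=g^m/\int_Zg^m$.

The metric $g$ is Gauduchon, so the following theorem of Li, Zhang and Zhang [LZZ] applies. *For every $a<\mu_{\min}(N,\Omega)$, there is a Hermitian metric on $N$ whose Chern curvature $F_N$ satisfies*
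$$\tfrac i{2\pi}F_N\wedge\Omega\ >\ a\,dV\cdot\mathrm{Id}_N .\tag{3.3.3}$$

**Lemma 3.3.4:** *For any normal bundle $N$, a balanced form $\Omega$ spreads up to degree $\mu_{\min}(N,\Omega)$.*

*Proof.* Fix $a$ and a metric satisfying (3.3.3). Since $\Omega$ is closed, the elliptic operator $u\mapsto dd^cu\wedge\Omega$ is formally self-adjoint, and its kernel consists of the constants. There is therefore a closed form $\eta=c\,\omega+dd^cu$ with $\eta\wedge\Omega=a\,dV$.

Give $W=\pi^*N/\mathcal O(-1)$ the quotient metric, and set
$$S=\det\big(\tfrac i{2\pi}F_W-\pi^*\eta\cdot\mathrm{Id}_W\big)\wedge\pi^*\Omega .$$
This form is smooth and closed. Also $\pi_*S=\Omega$, because $c_{r-1}(W)$ has integral one on each fiber.

*Positivity.* At a given point of $E$, take a holomorphic frame $e_0,\dots,e_{r-1}$ of $N$ that is unitary to first order, with $e_0$ spanning the given line. Let $w_1,\dots,w_{r-1}$ be the corresponding affine coordinates on the fiber. At this point, the curvature formula for a quotient bundle shows that the matrix in the determinant has entries
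$$\tfrac i{2\pi}\,dw_j\wedge d\bar w_l+\pi^*\rho_{jl},$$
where $\rho_{jl}$ are the entries of $\frac i{2\pi}F_N-\eta\cdot\mathrm{Id}$. By (3.3.3), after a constant unitary change of $e_1,\dots,e_{r-1}$, one has $\rho_{jl}\wedge\Omega=\delta_{jl}K_j\,dV$ with $K_j>0$.

Terms of the determinant containing two factors $\rho$ vanish against $\pi^*\Omega$, for reasons of degree. With $\tau_j=\frac i{2\pi}dw_j\wedge d\bar w_j$, what remains is
$$S=(r-1)!\,\prod_j\tau_j\wedge\pi^*\Omega+(r-2)!\sum_jK_j\prod_{l\ne j}\tau_l\wedge\pi^*dV\ \ge0 .$$

*Degree.* By the Whitney formula, the product of $-h-\pi^*\{\eta\}$ with the class of the determinant is pulled back from $Z$. Since $\dim E>\dim Z$, it follows that $S\cdot(-h-\pi^*\{\eta\})=0$. Hence $S\cdot E=\int_Z\eta\wedge\Omega=a$. ∎

### 3.4 The numerical criterion

Let $Z_1,\dots,Z_k$ be disjoint connected submanifolds of positive dimension and of codimension at least 2. Let $T=T_0+\sum_iT_i$, where $T_i\in\mathcal C(Z_i)$ and $T_0$ charges no analytic set of codimension $\ge2$.

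Let $p:Y\to X$ be the blow-up of all the $Z_i$, with exceptional divisors $E_i$. The class of $E_i$ has a representative supported near $E_i$. Hence $\widetilde T_0\cdot E_i=e(T_0,Z_i)$. Denote this number by $e_i$.

**Lemma 3.4.1:** *Suppose that each $T_i$ spreads up to some degree $b_i$ with $e_i+b_i\ge0$. Suppose also that either $T\cdot D\ge0$ for every prime divisor $D$, or $T_0=0$. Then $T$ is smoothable.*

*Proof.* For $\delta>0$, choose $S_i$ as in Definition 3.3.1 with $S_i\cdot E_i=-e_i-\delta$. The current $T'=\widetilde T_0+\sum_iS_i$ charges no analytic set of codimension $\geq2$ in $Y$. It satisfies $p_*T'=T$ and $T'\cdot E_i=-\delta$.

Any other prime divisor of $Y$ is a strict transform $\widetilde D=p^*D-\sum_im_iE_i$, with $m_i\ge0$. Under the first alternative,
$$T'\cdot\widetilde D=T\cdot D+\delta\sum_im_i\ge0 .$$
Under the second, $T'$ does not charge $\widetilde D$. Then $T'\cdot\widetilde D\ge0$ by Proposition 2.3.1, applied on $Y$ with $P=[\widetilde D]$.

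Fix a Kähler form $\omega_Y$ with $\int_{E_i}\omega_Y^{n-1}\ge1$ for all $i$. By Proposition 3.1.1.b, the current $T'+\delta\,\omega_Y^{n-1}$ is smoothable on $Y$. By Lemma 3.2.1.b, $T+\delta\,p_*\omega_Y^{n-1}$ is smoothable on $X$. Let $\delta\to0$. ∎

**Lemma 3.4.2:** *Suppose that $T$ is smoothable. If $\gamma$ is a $(1,1)$-class on $Z_i$ such that $h+\pi^*\gamma$ is nef on $E_i$, then $e_i+T_i\cdot\gamma\ge0$.*

*Proof.* Take $T'$ as in Lemma 3.2.1.c. Outside the exceptional divisors it coincides with $\widetilde T_0$. So $T'=\widetilde T_0+\sum_jS_j$, where $S_j=\mathbf 1_{E_j}T'\in\mathcal C(E_j)$ and $\pi_*S_j=T_j$. The equality $T'\cdot E_i=0$ reads $S_i\cdot h=e_i$. Therefore
$$0\le S_i\cdot(h+\pi^*\gamma)=e_i+T_i\cdot\gamma .\qquad∎$$

*Proof of Theorem 1.1.1.* The first assertion is Proposition 3.1.1.a. Condition 1 is necessary because it holds for balanced forms. Condition 2 is necessary by Lemma 3.4.2 with $\gamma=c_1(N_i)/r_i$. Together they are sufficient by Lemmas 3.3.2 and 3.4.1. ∎

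*Proof of Proposition 1.2.3.* Sufficiency follows from Lemmas 3.3.4 and 3.4.1, with $\Omega$ the constant $\lambda_i$. For necessity, let $\gamma$ be the class of degree $\mu_{\max}(N_i)$ on $C_i$. The twist of $N_i^*$ by $\gamma$ has no quotient of negative degree, so it is nef [Laz, §6.4]. This means that $h+\pi^*\gamma$ is nef, and Lemma 3.4.2 applies. ∎

### 3.5 Splitting an arbitrary current

*Proof of Theorem 1.1.2.* The current $T$ charges no point. Suppose that a current of $\mathcal C(X)$ charges no analytic set of dimension less than $d$. Distinct irreducible analytic sets of dimension $d$ then meet in null sets, so at most countably many of them are charged. The restrictions of the current to these sets are closed, and they can be subtracted from it.

Doing this for $d=1,\dots,n$ gives a series $T=\sum_jT_j$ that converges in mass. Each $T_j\in\mathcal C(X)$ is supported on an irreducible analytic set $A_j$ and charges no proper analytic subset of $A_j$.

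Desingularize $A_j$ by blowing up smooth centers lying over its singular locus. Its strict transform is a compact Kähler manifold $Z_j$, with a map $f_j:Z_j\to X$. By Lemma 3.2.1.a and the support theorem, $T_j=(f_j)_*R_j$, where $R_j\in\mathcal C(Z_j)$ charges no proper analytic subset.

If $Z_j$ is a curve, then $R_j$ is a constant. Otherwise $R_j$ is a limit of balanced forms, by Proposition 3.1.1.a. Truncating the series proves the first assertion.

Now suppose that the tangent bundle $\mathrm TX$ is nef. It suffices to show that $f_*\Omega$ is smoothable for every such $f:Z\to X$ and every balanced form $\Omega$ on $Z$. View $\Omega$ as a current on the graph of $f$ in $Z\times X$. The normal bundle of this graph is $f^*\mathrm TX$, which is nef of rank $n\geq 2$.

Let $G$ be a torsion-free quotient of $f^*\mathrm TX$. After a modification, $\det G$ is the sum of an effective divisor and a line bundle quotient of an exterior power of the pulled-back bundle. The latter is nef [DPS], so $\Omega\cdot c_1(G)\geq0$. Thus $\mu_{\min}(f^*\mathrm TX,\Omega)\ge0$.

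By Lemma 3.3.4, and Lemma 3.4.1 with $T_0=0$, the current on the graph is smoothable in $Z\times X$. Direct image under the submersion $Z\times X\to X$ takes smooth closed positive forms to smooth closed positive forms. Hence $f_*\Omega$ is smoothable. ∎
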